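\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\hd}{\hat{\delta}}

\title[Fractional clique decompositions of partite graphs]{Fractional Clique Decompositions of Partite Graphs: the Order of the Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a balanced $K_r$-divisible $r$-partite graph has a fractional $K_r$-decomposition if each vertex misses at most a proportion $1/(6r-4)$ of each other class. For large $r$, a proportion $(1-o(1))/(2r)$ may be missed. Montgomery proved this with the proportion $1/(10^6r^3)$, and the best bound announced since is $1/(30r^2)$. Our bounds are the first of the correct order in $r$, and for large $r$ they are within a factor $1.66$ of best possible. They give corresponding results for exact decompositions and for the completion of mutually orthogonal Latin squares. They also improve the bound $1-1/(100r)$ for graphs which are not partite.
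\end{abstract}

\maketitle

\section{Introduction}

A \emph{$K_r$-decomposition} of a graph $G$ is a partition of its edges into copies of $K_r$. A \emph{fractional $K_r$-decomposition} is an assignment of non-negative weights to the copies of $K_r$ in $G$ under which the copies through each edge have total weight~$1$. For large graphs of high minimum degree, the work of Haxell and R\"odl~\cite{HR} and of Barber, K\"uhn, Lo and Osthus~\cite{BKLO} largely reduces the search for the first kind of decomposition to the search for the second. Improving on~\cite{BKLMO}, Montgomery~\cite{M19} found a fractional $K_r$-decomposition in every $n$-vertex graph with minimum degree at least $(1-1/(100r))n$. For triangles, Delcourt and Postle~\cite{DP} recently obtained the optimal bound $3n/4$.

Our subject is the partite form of this problem. Let $G$ be an $r$-partite graph on $(V_1,\ldots,V_r)$, and call it \emph{balanced} if its classes have equal size. Every copy of $K_r$ through a vertex $v$ uses one edge from $v$ to each other class. So $G$ can only have a fractional $K_r$-decomposition if each vertex has equally many neighbours in all the other classes, in which case we call $G$ \emph{$K_r$-divisible}. Write
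\[
\hd(G)=\min\{d(v,V_j): j\in[r],\ v\notin V_j\}.
\]
Let $\hd^*_r$ be the infimum of those $c$ such that, for all large $n$, every $K_r$-divisible $r$-partite graph with classes of size $n$ and $\hd(G)\geq cn$ has a fractional $K_r$-decomposition.

Barber, K\"uhn, Lo, Osthus and Taylor~\cite{BKLOT} showed that $\hd^*_r\geq 1-1/(r+1)$, and Montgomery~\cite{M17} showed that $\hd^*_r\leq 1-1/(10^6r^3)$. As reported in~\cite{ABLP}, Longbrake, Simkin, Yepremyan and Zheng have announced the bound $\hd^*_r\le 1-1/(30r^2)$. We prove that the lower bound has the correct order, that is, $\hd^*_r=1-\Theta(1/r)$.

\begin{theorem}\label{main}
Let $r\geq 3$ and $n\in\N$. Every $K_r$-divisible $r$-partite graph $G$ with classes of size $n$ and $\hd(G)\geq \big(1-\frac{1}{6r-4}\big)n$ has a fractional $K_r$-decomposition.
\end{theorem}

When $r$ is large, a refinement of the argument improves the constant.

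\begin{theorem}\label{large}
For each $\e>0$ there is some $r_0$ such that the following holds for all $r\geq r_0$ and $n\in\N$. Every $K_r$-divisible $r$-partite graph $G$ with classes of size $n$ and $\hd(G)\geq \big(1-\frac{1}{(2+\e)r}\big)n$ has a fractional $K_r$-decomposition.
\end{theorem}

By~\cite[Corollary~1.6]{BKLOT}, if $r\geq 3$, $\e>0$ and $n$ is sufficiently large, then every $K_r$-divisible $r$-partite graph with classes of size $n$ and $\hd(G)\geq(\hd^*_r+\e)n$ has a $K_r$-decomposition. We therefore get the following.

\begin{theorem}\label{exact}
Let $r\geq 3$ and let $n$ be sufficiently large. Every $K_r$-divisible $r$-partite graph $G$ with classes of size $n$ and $\hd(G)\geq (1-1/(6r))n$ has a $K_r$-decomposition. For each $\e>0$, the constant $6$ may be replaced by $2+\e$ once $r$ is large enough.
\end{theorem}

Theorem~\ref{exact} can be read as a completion result (see~\cite{BKLOT}). Take $r-2$ mutually orthogonal partial Latin squares of large order $n$ with the same filled cells, in each of which every row, column and symbol is used at most $n/(6r)$ times. Then they extend to $r-2$ mutually orthogonal Latin squares.

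Theorem~\ref{main} improves on all the bounds we know of for every $r\geq 4$. For $r=3$ more is known. After work of Bowditch and Dukes~\cite{BD} and of Yu and Feng~\cite{YF}, He and Cheng~\cite{HC} proved that $\hd^*_3\le 4/5$. Independently, Allsop, Bowtell, Lesgourgues and Petrova~\cite{ABLP} proved that $\hd^*_3<0.769$.

As noted in~\cite{M17}, the partite problem contains the non-partite one. Given a graph $G$, form $\hat G$ on $V(G)\times[r]$ by joining $(u,i)$ to $(v,j)$ whenever $uv\in E(G)$ and $i\neq j$. Then $\hat G$ is $K_r$-divisible and $\hd(\hat G)=\delta(G)$. Moreover, projecting or lifting the weights and rescaling shows that $\hat G$ has a fractional $K_r$-decomposition exactly when $G$ has one. Our theorems therefore also improve the bound in~\cite{M19}.

\begin{theorem}\label{nonpartite}
For $r\geq 3$, every $n$-vertex graph with minimum degree at least $\big(1-\frac{1}{6r-4}\big)n$ has a fractional $K_r$-decomposition. For each $\e>0$, we may replace $6r-4$ by $(2+\e)r$ once $r$ is large enough.
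\end{theorem}

Montgomery~\cite{M17} conjectured that $\hd(G)\geq(1-1/(r+1))n$ is enough in Theorem~\ref{main} when $n$ is large. Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP} disproved this for each $r\geq4$. Their examples give the upper bound, and Theorem~\ref{large} gives the lower bound, in
\begin{equation}\label{gap}
\frac{1/2-o(1)}{r}\;\leq\; 1-\hd^*_r\;\leq\;\frac{2\sqrt2-2+o(1)}{r}\qquad\text{as }r\to\infty.
\end{equation}
The two sides differ by a factor less than $1.66$. We do not determine the constant.

The proof in~\cite{M17} corrects a uniform weighting of the cliques by local changes. We instead build a random clique one vertex at a time, in such a way that what remains is always a problem of the same kind. This induction is the main new idea, and some of the tools used to carry it out have close precedents. Linear programming duality is central to~\cite{DP}, and dual weights are normalised by vertex potentials in~\cite{ABLP} and~\cite{HC}. In particular, He and Cheng~\cite{HC} normalise with a minimum weight perfect matching and then route weight along short paths in each neighbourhood. Our Lemmas~\ref{criterion} and~\ref{gadget} are relatives of these two steps. The removal of cliques in Lemma~\ref{remove} comes from~\cite{BKLMO}, and its use in partite graphs was suggested in~\cite[Section~6]{M17}. The question of which pair distributions can be realised has also been studied for point processes (see~\cite{KLS}).

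We fix some notation below, and in Section~\ref{sec:sketch} we outline the proof and the remaining sections.

\subsection{Notation}
We write $[r]=\{1,\ldots,r\}$, and $d(v,X)$ for the number of neighbours of $v$ in $X$. In a $K_r$-divisible graph, $d_v$ is the number of neighbours of $v$ in any one of the other classes.

All our measures are on finite sets, so integrals are finite sums. A \emph{coupling} of probability measures $p$ on $Y$ and $q$ on $Z$ is a probability measure on $Y\times Z$ with marginals $p$ and $q$. Let $\sigma$ and $\tau$ be measures on $Y$ and $Z$, and let $F$ be a function on $Y\times Z$. With respect to $(\sigma,\tau)$, the \emph{row integral} of $F$ at $y$ is $\int F(y,z)\,d\tau(z)$, and its \emph{column integral} at $z$ is $\int F(y,z)\,d\sigma(y)$. If all of these equal $\kappa$, then $F$ is \emph{$\kappa$-regular}. Unless we say otherwise, such conditions are only required at points of positive measure. Unprimed functions such as $s$ and $x$ will take the argument $y\in Y$, and their primed counterparts $s'$ and $x'$ the argument $z\in Z$. We often omit these arguments.

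\section{Proof sketch}\label{sec:sketch}

After scaling, a fractional $K_r$-decomposition of $G$ is a random clique $(X_1,\ldots,X_r)$ in which each pair $(X_i,X_j)$ is a uniformly random edge between $V_i$ and $V_j$. We forget the graph and keep only two properties of these prescribed pair distributions. The first is that they agree on the distribution of each $X_i$, which is $K_r$-divisibility. The second is that each is at most $1/(1-\delta)$ times the product of its marginals, for some small $\delta$. We call such a family \emph{$\delta$-flat}.

Choose $X_1$ from its prescribed distribution. The conditional distribution of each other $X_i$ is then forced. The conditional distribution of a pair $(X_i,X_j)$ is not forced: it need only have the right marginals and the right average over $X_1$. We will choose it to be $(\delta+O(\delta^2))$-flat. Each pair $i,j$ can be treated on its own, so this is a problem about only three classes, and $r$ plays no part in it. The quantity $1/\delta$ thus falls by a constant for each vertex chosen, and we can choose $r$ vertices if $1/\delta$ starts at a suitable multiple of $r$.

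There are three contributions to the increase in $\delta$. Conditioning shrinks each class by a factor $1-\delta$, which costs about $\delta^2$. Two given vertices may both survive the conditioning with probability only $1-2\delta$, rather than $(1-\delta)^2$, which costs another $\delta^2$. Finally, the restricted pair distribution has slightly wrong marginals, and repairing them with a gadget costs about $2\delta^2$. For Theorem~\ref{large} we choose many vertices before making any repair. Errors made in $V_i$ at one step can then be cancelled against errors made in $V_j$ at a different step, which removes the third contribution.

In Section~\ref{sec:flat} we introduce flat systems and reduce the three-class problem to a pair of inequalities. In Section~\ref{sec:gadget} we construct the gadget. We prove Theorem~\ref{main} in Section~\ref{sec:one} and Theorem~\ref{large} in Section~\ref{sec:many}. Section~\ref{sec:limits} discusses what remains open.

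\section{Flat systems}\label{sec:flat}

We begin with the objects on which the induction runs.

\begin{definition}
An \emph{$r$-system} $\PP$ consists of probability measures $p_i$ on finite sets $V_i$, $i\in[r]$, called its \emph{marginals}, and a coupling $P_{ij}$ of $p_i$ and $p_j$ for each pair $i,j$ of distinct indices. Here $P_{ji}$ is the transpose of $P_{ij}$. The system is \emph{realisable} if there is a random vector $(X_1,\ldots,X_r)$ in which each $(X_i,X_j)$ has distribution $P_{ij}$.

For $0\le\delta<1$, a coupling $P$ of $p$ and $q$ is \emph{$\delta$-flat} if $(1-\delta)P(y,z)\leq p(y)q(z)$ for all $y$ and $z$. A system is \emph{$\delta$-flat} if all its couplings are.
\end{definition}

A $\delta$-flat system is also $\eta$-flat for every $\eta\in[\delta,1)$. We average systems on the same sets by averaging their marginals and their couplings. An average of realisable systems is realisable, and every $2$-system is realisable. Call a coordinate $i$ \emph{fixed} if $p_i$ is a point mass. Every coupling involving a fixed coordinate is a product measure, and so is $0$-flat. Deleting a fixed coordinate does not affect realisability.

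If $P$ is a $\delta$-flat coupling of $p$ and $q$, its \emph{$\delta$-defect} is the function $h:Y\times Z\to[0,1]$ given by
\begin{equation}\label{defect}
(1-\delta)P(y,z)=(1-h(y,z))\,p(y)q(z),
\end{equation}
where we set $h(y,z)=\delta$ if $p(y)q(z)=0$. Summing~\eqref{defect} over either variable shows that $h$ is $\delta$-regular with respect to $(p,q)$. By our convention, this holds at the points of measure zero as well. Under $P$, the distribution of the second coordinate given that the first is $y$ is $(1-h(y,\cdot))q/(1-\delta)$.

Now let $r\geq3$, and let $G$ be a $K_r$-divisible $r$-partite graph with at least one edge. The number of edges from $V_i$ to any other class is $\sum_{v\in V_i}d_v$. Hence every two classes are joined by the same number of edges, say $e_G$. Let $\PP(G)$ be the system in which $p_i(v)=d_v/e_G$ and $P_{ij}$ is uniform on the edges between $V_i$ and $V_j$.

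\begin{proposition}\label{realise}
If $\PP(G)$ is realisable, then $G$ has a fractional $K_r$-decomposition.
\end{proposition}
\begin{proof}
With probability $1$, a realisation is a copy of $K_r$ in $G$, and it contains each edge with probability $1/e_G$. Give each copy of $K_r$ a weight equal to $e_G$ times its probability.
\end{proof}

If $\hd(G)\geq(1-\delta)n$ but the degrees in $G$ are uneven, then $\PP(G)$ may only be about $2\delta$-flat. Removing some cliques first avoids most of this loss.

\begin{lemma}\label{remove}
Let $r\geq3$ and $0\le\delta\leq 1/(2r)$. Let $G$ be a $K_r$-divisible $r$-partite graph with classes of size $n$ and $\hd(G)\geq(1-\delta)n$. Then we can delete edge-disjoint copies of $K_r$ from $G$ to leave a $K_r$-divisible graph $G'$ for which $\PP(G')$ is $(\delta+(r-1)\delta^2)$-flat.
\end{lemma}
\begin{proof}
By decreasing $\delta$, we may assume that $\delta n$ is an integer. Delete copies of $K_r$ for as long as this keeps $\hd\geq(1-\delta)n$, and let $G'$ be the result. It is still $K_r$-divisible. Let $W_i$ be the set of $v\in V_i$ with $d_v>(1-\delta)n$ in $G'$. If every $W_i$ had more than $(r-1)\delta n$ vertices, we could greedily find a copy of $K_r$ in their union and delete it. So some $W_i$ has at most $(r-1)\delta n$ vertices, and summing degrees over $V_i$ gives $e_{G'}\leq(1-\delta+(r-1)\delta^2)n^2$. For each edge $yz$ of $G'$, with $y\in V_j$ and $z\in V_l$, we then have
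\[
\frac{p_j(y)p_l(z)}{P_{jl}(y,z)}=\frac{d_yd_z}{e_{G'}}\geq\frac{(1-\delta)^2}{1-\delta+(r-1)\delta^2}\geq 1-\delta-(r-1)\delta^2.\qedhere
\]
\end{proof}

Our main task will be to write a given coupling as an average of flat couplings with prescribed random marginals. The next lemma shows that we never have to get the average exactly right. It is enough to be able to avoid an arbitrary sparse regular set of pairs while giving enough weight to all the others.

\begin{lemma}\label{criterion}
Let $\delta,\delta',\kappa\in[0,1)$ and $m,M>0$ satisfy $(1-\delta')mM\leq1$. Let $P$ be a $\delta$-flat coupling of strictly positive probability measures $p$ on $Y$ and $q$ on $Z$. On a finite probability space, let $s:Y\to[0,1]$ and $s':Z\to[0,1]$ be random functions such that
\[
\int s\,dp=\int s'\,dq=m\ \text{ always},\quad\text{and}\quad \E s(y)=\E s'(z)=m\ \text{ for all }y,z.
\]
Put $\sigma=sp$ and $\tau=s'q$. Suppose that, for every $k:Y\times Z\to[0,1]$ which is $\kappa$-regular with respect to $(p,q)$, there is a random function $\theta:Y\times Z\to[0,M]$ on the same space with the following properties.
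\begin{enumerate}
\item[(i)] It is always $1$-regular with respect to $(\sigma,\tau)$.
\item[(ii)] If $k(y,z)=1$, then $\theta(y,z)=0$.
\item[(iii)] If $k(y,z)=0$, then $\E[s(y)s'(z)\theta(y,z)]\geq m/(1-\delta)$.
\end{enumerate}
Then $P=\E Q$ for some random $\delta'$-flat coupling $Q$ of $\sigma/m$ and $\tau/m$ on this space.
\end{lemma}
\begin{proof}
Let $\RR$ be the set of expectations of such random couplings $Q$. It is compact and convex, and its members are couplings of $p$ and $q$. Suppose that $P\notin\RR$. Then there is a function $f$ on $Y\times Z$ with
\begin{equation}\label{separate}
\int f\,dR>\int f\,dP\qquad\text{for all }R\in\RR.
\end{equation}
Since $P$ and $R$ have the same marginals, \eqref{separate} is unaffected if we add to $f$ a function of $y$ alone or of $z$ alone.

Among the $\kappa$-regular functions $k:Y\times Z\to[0,1]$, choose one which maximises $\iint fk\,dp\,dq$. By linear programming duality, there are multipliers $\alpha(y)$ and $\alpha'(z)$ for the regularity constraints such that $k$ maximises $\iint(f-\alpha-\alpha')k\,dp\,dq$ over all functions into $[0,1]$. Replace $f$ by $f-\alpha-\alpha'$. Now $k=1$ wherever $f>0$, and $k=0$ wherever $f<0$.

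Take $\theta$ for this $k$, and let $Q(y,z)=\theta(y,z)\sigma(y)\tau(z)/m$. By (i), $Q$ is a coupling of $\sigma/m$ and $\tau/m$. It is $\delta'$-flat because $(1-\delta')mM\leq1$. Thus $R=\E Q$ lies in $\RR$. Where $f>0$, (ii) gives $R=0\leq P$. Where $f<0$, (iii) gives $R(y,z)\geq p(y)q(z)/(1-\delta)\geq P(y,z)$. Hence $\int f\,dR\leq\int f\,dP$, which contradicts~\eqref{separate}.
\end{proof}

\section{Gadgets}\label{sec:gadget}

We need to change the row and column integrals of a function while using only permitted pairs. Take a path $y\,z_1\,y_1\,z$ of permitted pairs, add weight to $yz_1$ and $y_1z$, and remove the same weight from $y_1z_1$. This changes only the row integral at $y$ and the column integral at $z$. Our gadget is an average of such changes. In the following lemma, $\zeta$ records the extent to which each pair is permitted.

\begin{lemma}\label{gadget}
Let $\sigma$ and $\tau$ be measures on $Y$ and $Z$, each of total mass $m$. Let $\zeta:Y\times Z\to[0,1]$ be such that the row and column integrals of $1-\zeta$ are at most $\kappa$, where $\kappa<m/2$. Let $x$ and $x'$ be non-negative functions on $Y$ and $Z$ with $\int x\,d\sigma=\int x'\,d\tau=\bar x$. Then there is a function $\pi$ with row integrals $x(y)$ and column integrals $x'(z)$ such that
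\[
-\frac{\bar x}{(m-\kappa)(m-2\kappa)}\,\zeta(y,z)\;\leq\;\pi(y,z)\;\leq\;\frac{x(y)+x'(z)}{m-2\kappa}\,\zeta(y,z).
\]
\end{lemma}
\begin{proof}
Set $\pi=0$ on pairs of measure zero, and ignore points of measure zero from now on. If $\bar x=0$, take $\pi=0$. Otherwise, let
\[
\Theta(y,z)=\iint\zeta(y,z_1)\zeta(y_1,z_1)\zeta(y_1,z)\,d\tau(z_1)\,d\sigma(y_1).
\]
Since $\int\zeta(y,z_1)\zeta(y_1,z_1)\,d\tau(z_1)\geq m-2\kappa$, we have
\begin{equation}\label{paths}
\Theta(y,z)\geq(m-2\kappa)\int\zeta(y_1,z)\,d\sigma(y_1)\geq(m-2\kappa)(m-\kappa).
\end{equation}
Give the path $y\,z_1\,y_1\,z$ the weight
\[
F(y,z_1,y_1,z)=\frac{x(y)x'(z)}{\bar x}\cdot\frac{\zeta(y,z_1)\zeta(y_1,z_1)\zeta(y_1,z)}{\Theta(y,z)}.
\]
Obtain $\pi^{(1)}(y,z_1)$, $\pi^{(2)}(y_1,z_1)$ and $\pi^{(3)}(y_1,z)$ by integrating $F$ over the two variables not displayed. Regard all three as functions on $Y\times Z$, and let $\pi=\pi^{(1)}-\pi^{(2)}+\pi^{(3)}$.

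The row integrals of $\pi^{(1)}$ are given by $x$, while $\pi^{(2)}$ and $\pi^{(3)}$ have equal row integrals. The column integrals of $\pi^{(3)}$ are given by $x'$, while $\pi^{(1)}$ and $\pi^{(2)}$ have equal column integrals. So $\pi$ has the required integrals.

Using $\zeta(y_1,z_1)\le1$ and the first inequality in~\eqref{paths}, we get $\pi^{(1)}\leq x\zeta/(m-2\kappa)$. By symmetry, $\pi^{(3)}\leq x'\zeta/(m-2\kappa)$. Finally, \eqref{paths} gives $\pi^{(2)}\leq\bar x\zeta/((m-\kappa)(m-2\kappa))$. As all three functions are non-negative, the bounds on $\pi$ follow.
\end{proof}

Lemma~\ref{remove} loses a constant factor when $\delta$ has order $1/r$, which we cannot afford in Theorem~\ref{large}. As a first use of the gadget, we remove this loss for small $\delta$. We toss one coin, and use it to bias all the classes slightly towards, or all slightly away from, their vertices of high degree.

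\begin{lemma}\label{balance}
For each $\gamma>0$, the following holds for all sufficiently small $\delta>0$ and all $r\geq3$ and $n\in\N$. If $G$ is a $K_r$-divisible $r$-partite graph with classes of size $n$ and $\hd(G)\geq(1-\delta)n$, then $\PP(G)$ is the average of two $(1+2\gamma)\delta$-flat systems.
\end{lemma}
\begin{proof}
Implicit constants in this proof depend only on $\gamma$. Let $\mu$ denote the uniform probability measure on any one class, and let $\beta=(1+\gamma)\delta$. For each vertex $v$, put $\rho(v)=d_v/n$ and $w(v)=\rho(v)-(1-\beta)\in[\gamma\delta,\beta]$. Their averages $\bar\rho$ and $\bar w$ over a class do not depend on the class. Let
\[
\psi(v)=\frac{w(v)-\bar w}{\rho(v)\sqrt{\bar w}}=O(\delta^{1/2}).
\]
On each class $\int\rho\psi\,d\mu=0$, so $(1+\psi)p_i$ and $(1-\psi)p_i$ are probability measures. They will be the marginals of our two systems.

Fix classes $Y=V_i$ and $Z=V_j$, and let $\chi$ be the indicator function of the edges between them. Let $\xi(y)=\int\chi(y,z)\psi(z)\,d\mu(z)$, and define $\xi'(z)$ symmetrically. Then $\xi(y)=\int(\chi(y,z)-\rho(z))\psi(z)\,d\mu(z)=O(\delta^{3/2})$ and $\int\xi\,d\mu=\int\rho\psi\,d\mu=0$, and likewise for $\xi'$. Choose $L=O(\delta^{3/2})$ with $L\geq|\xi|,|\xi'|$ everywhere. Apply Lemma~\ref{gadget}, with $\zeta=\chi$, once to $(\xi+L,\xi'+L)$ and once to $(L,L)$, and subtract. This gives a function $\pi$ with row integrals $\xi$, column integrals $\xi'$, and $|\pi|\leq O(\delta^{3/2})\chi$.

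The function $\chi\cdot(\psi(y)+\psi(z))-\pi$ has row and column integrals given by $\rho\psi$. Therefore
\[
P^{\pm}_{ij}(y,z)=\frac{\chi(y,z)\pm\big(\chi(y,z)(\psi(y)+\psi(z))-\pi(y,z)\big)}{\bar\rho\, n^2}
\]
is a coupling of $(1\pm\psi)p_i$ and $(1\pm\psi)p_j$, and these two couplings have average $P_{ij}$. On an edge $yz$, the ratio of $P^\pm_{ij}$ to the product of its marginals is
\begin{align*}
\frac{\bar\rho}{\rho(y)\rho(z)}&\cdot\frac{1\pm(\psi(y)+\psi(z))+O(\delta^{3/2})}{(1\pm\psi(y))(1\pm\psi(z))}\\
&=1+\beta+\bar w-w(y)-w(z)-\psi(y)\psi(z)+O(\delta^{3/2})\\
&=1+\beta-w(y)w(z)/\bar w+O(\delta^{3/2}).
\end{align*}
For small $\delta$ this is at most $1+(1+2\gamma)\delta$, so both couplings are $(1+2\gamma)\delta$-flat.
\end{proof}

\section{Fixing one vertex}\label{sec:one}

We can now carry out one step of the induction.

\begin{lemma}\label{onestep}
Let $N\geq12$ be real, let $\PP$ be a $(1/N)$-flat $r$-system, let $t\in[r]$, and let $X$ have distribution $p_t$. Then there is a $1/(N-5)$-flat system $\PP^X$, determined by $X$, whose $t$th marginal is the point mass at $X$, such that $\E\PP^X=\PP$.
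\end{lemma}
\begin{proof}
Let $\delta=1/N$, $m=1-\delta$, $\kappa=1/(N-3)$ and $c=1/(m-2\kappa)$. As $N\geq12$, we have $\delta+2\kappa\leq\min\{1/3,\,3/(N-3)\}$. Hence
\begin{equation}\label{numbers}
c\leq\frac32,\qquad c\leq\frac{N-3}{N-6},\qquad\text{and}\qquad\kappa-\delta=3\kappa\delta.
\end{equation}
For each $i\neq t$, let the $i$th marginal of $\PP^X$ be the conditional distribution given $X$ under $P_{ti}$. The couplings involving $t$ are then determined, and they have the correct expectations. It remains to choose the coupling for each pair of distinct indices $i,j\neq t$.

Fix such a pair. Let $p=p_i$ and $q=p_j$, and let $Y$ and $Z$ be their supports. Let $h(y)$ and $h'(z)$ be the $\delta$-defects of $P_{ti}$ at $(X,y)$ and of $P_{tj}$ at $(X,z)$. Then
\[
\E h(y)=\E h'(z)=\int h\,dp=\int h'\,dq=\delta.
\]
With $s=1-h$, $s'=1-h'$, $\sigma=sp$ and $\tau=s'q$, the $i$th and $j$th marginals of $\PP^X$ are $\sigma/m$ and $\tau/m$. We will apply Lemma~\ref{criterion} to $P_{ij}$.

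Let $k:Y\times Z\to[0,1]$ be $\kappa$-regular with respect to $(p,q)$, and put $\zeta=1-k$. With respect to $(\sigma,\tau)$, the row and column integrals of $\zeta$ are $m-\kappa+x(y)$ and $m-\kappa+x'(z)$, where
\[
x(y)=\int k(y,z)h'(z)\,dq(z)\qquad\text{and}\qquad x'(z)=\int k(y,z)h(y)\,dp(y).
\]
We have $0\leq x,x'\leq\delta$ and $\E x(y)=\E x'(z)=\kappa\delta$. Both $\int x\,d\sigma$ and $\int x'\,d\tau$ equal $\iint\zeta\,d\sigma\,d\tau-m(m-\kappa)$, and this common value is at most $\int x\,dp=\kappa\delta$. Take $\pi$ from Lemma~\ref{gadget}, and let
\[
\theta=\frac{\zeta-\pi}{m-\kappa}.
\]
Then $\theta$ is $1$-regular, and it vanishes where $k=1$. It is non-negative, since $\pi\leq2c\delta\zeta\leq\zeta$. Where $k=0$, we use $ss'\geq1-h-h'$ and~\eqref{numbers} to get
\[
(m-\kappa)\,\E[ss'\theta]\geq\E[ss']-c\,\E[x+x']\geq1-2\delta-3\kappa\delta=m-\kappa.
\]
Thus $\E[ss'\theta]\geq1=m/(1-\delta)$, and (i)--(iii) in Lemma~\ref{criterion} hold.

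Finally, $\theta\leq M:=\big(1+c\kappa\delta/(m-\kappa)\big)/(m-\kappa)$, and
\[
\frac1{mM}\geq\frac{m-\kappa}{m}\Big(1-\frac{c\kappa\delta}{m-\kappa}\Big)=1-\frac{N+c}{(N-1)(N-3)}\geq1-\frac1{N-5}.
\]
The last inequality is equivalent to $c(N-5)\leq N+3$. This follows from~\eqref{numbers}, as $(N-3)(N-5)\leq(N+3)(N-6)$ for $N\geq7$. Lemma~\ref{criterion} now gives the required coupling.
\end{proof}

Repeating this step realises any sufficiently flat system.

\begin{theorem}\label{flat}
For each $r\geq2$, every $1/(5r-3)$-flat $r$-system is realisable.
\end{theorem}
\begin{proof}
This is immediate for $r=2$. For $r\geq3$, Lemma~\ref{onestep} with $N=5r-3\geq12$ writes the system as an average of $1/(5(r-1)-3)$-flat systems with a fixed coordinate. Deleting that coordinate and using induction, we see that each of these is realisable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
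Apply Lemma~\ref{remove} with $\delta=1/(6r-4)$. Since
\[
\delta+(r-1)\delta^2\leq\frac{\delta}{1-(r-1)\delta}=\frac1{5r-3},
\]
Theorem~\ref{flat} and Proposition~\ref{realise} give a fractional $K_r$-decomposition of the remaining graph $G'$. Give weight $1$ to each deleted copy of $K_r$.
\end{proof}

\section{Fixing many vertices at once}\label{sec:many}

In the proof of Lemma~\ref{onestep}, the row errors $x(y)$ and the column errors $x'(z)$ were each paid for separately. It would be cheaper to remove both together, by subtracting a multiple of $x(y)x'(z)$. However, $x(y)$ and $x'(z)$ may be strongly correlated, and then the pair $yz$ would lose too much weight on average. We avoid this by taking $b$ steps and only multiplying errors that come from different steps.

\begin{lemma}\label{manysteps}
For each $\gamma\in(0,1)$, the following holds for all sufficiently small $\delta>0$, where $b=\lceil\delta^{-1/4}\rceil$. For $r\geq b+2$, every $\delta$-flat $r$-system is an average of $(\delta+(2+5\gamma)b\delta^2)$-flat systems in which the first $b$ coordinates are fixed.
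\end{lemma}
\begin{proof}
Asymptotic notation refers to $\delta\to0$ with $\gamma$ fixed. It is uniform in all other data, including the outcome of the random choices. Put
\[
\Delta=b\delta^2,\qquad\eta=\frac{1}{\delta^{-1}-5b},\qquad\kappa=\delta+3\gamma\Delta,\qquad m_t=(1-\eta)^t,\qquad m=m_b.
\]
Both $\eta$ and $\kappa$ are $(1+o(1))\delta$. Also $1-m=(1+o(1))b\delta=o(1)$ and $\delta^2=o(\Delta)$.

Apply Lemma~\ref{onestep} to the coordinates $1,\ldots,b$ in turn. This gives random elements $X_1,\ldots,X_b$ and $\eta$-flat systems $\PP^0,\ldots,\PP^b$. Here $\PP^0$ is the given system, $\PP^t$ is determined by $X_1,\ldots,X_t$, and $\E\PP^b=\PP^0$. Write $\E_t$ for expectation conditional on $X_1,\ldots,X_{t-1}$. We will keep the marginals of $\PP^b$, and use Lemma~\ref{criterion} to replace its couplings by flatter ones with the same expectations. Couplings involving a fixed coordinate need no change.

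So fix $b<i<j$. Let $p$ and $q$ be the $i$th and $j$th marginals of $\PP^0$, and let $Y$ and $Z$ be their supports. Let $h_t(y)$ be the $\eta$-defect at $(X_t,y)$ of the coupling of coordinates $t$ and $i$ in $\PP^{t-1}$, and put $s_t=\prod_{l\leq t}(1-h_l)$. Define $h'_t$ and $s'_t$ in the same way, using $j$. By induction, the $i$th marginal of $\PP^t$ is $s_tp/m_t$, and
\begin{equation}\label{steps}
\E_th_t(y)=\eta,\qquad\int s_{t-1}h_t\,dp=\eta m_{t-1}.
\end{equation}
The same holds for the primed functions. Thus $s=s_b$ and $s'=s'_b$ are as in Lemma~\ref{criterion}. Let $\sigma=sp$ and $\tau=s'q$, and let $k:Y\times Z\to[0,1]$ be $\kappa$-regular with respect to $(p,q)$. We have to construct $\theta$.

We start by discounting pairs whose survival is positively correlated. Let $a_t(y,z)=\E_t[h_t(y)h'_t(z)]\in[0,\eta]$. By~\eqref{steps},
\begin{equation}\label{overlap}
\int a_ts'_{t-1}\,dq=\int a_ts_{t-1}\,dp=\eta^2m_{t-1}.
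\end{equation}
Define
\[
\phi_t=\prod_{l\leq t}\frac{1-2\eta}{1-2\eta+a_l},\qquad\zeta_t=(1-k)\phi_t,\qquad\zeta=\zeta_b.
\]
As $\E_t[(1-h_t)(1-h'_t)]=1-2\eta+a_t$, and $\phi_t$ is determined by $X_1,\ldots,X_{t-1}$, we have
\begin{equation}\label{martingale}
\E_t[\zeta_ts_ts'_t]=(1-2\eta)\zeta_{t-1}s_{t-1}s'_{t-1}.
\end{equation}
Moreover,
\begin{equation}\label{phi}
1-\phi_t=(1+O(b\delta))\sum_{l\leq t}a_l.
\end{equation}
By~\eqref{overlap} and~\eqref{phi}, the row and column integrals of $1-\zeta_t$ with respect to $(s_tp,s'_tq)$ are at most $\kappa+O(\Delta)\leq2\delta$.

The errors created at step $t$ are measured by
\[
g_t(y)=\int k\,s'_{t-1}(h'_t+a_t)\,dq\qquad\text{and}\qquad g'_t(z)=\int k\,s_{t-1}(h_t+a_t)\,dp.
\]
Put $g=\sum_tg_t$ and $g'=\sum_tg'_t$. We will use that
\begin{equation}\label{gbounds}
g\leq2\delta,\qquad\int g_t\,d\sigma\leq3\delta^2,\qquad\E_t[(1-h_t(y))g_t(y)]\leq\kappa\eta,
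\end{equation}
and the same bounds for the primed functions. For the first bound, $\sum_ts'_{t-1}h'_t=1-s'\le1$, so $g\leq\kappa+b\eta^2$. For the second, \eqref{steps} and~\eqref{overlap} give $\int g_t\,dp\leq\kappa\eta+\eta^2$. The third holds because $\E_t[(1-h_t(y))h'_t(z)]=\eta-a_t(y,z)$.

Since $s\leq1-h_t$ and $s'\leq1-h'_l$, we may apply the third bound at step $t$, or at the two steps $t$ and $l$ starting with the later one. This gives
\begin{equation}\label{cross}
\E[s\,g_t]\leq\kappa\eta,\qquad\text{and}\qquad\E[s(y)s'(z)g_t(y)g'_l(z)]\leq(\kappa\eta)^2\quad\text{if }t\neq l.
\end{equation}
From now on, row and column integrals are taken with respect to $(\sigma,\tau)$.

\begin{claim}\label{rows}
There is a non-random number $I=m-\kappa-\Delta+o(\Delta)$ such that the row and column integrals of $\zeta$ are $I+g(y)+e(y)$ and $I+g'(z)+e'(z)$, where $e,e'\geq0$, and where $\E e(y)$, $\E e'(z)$, $\int e\,d\sigma$ and $\int e'\,d\tau$ are all $o(\Delta)$.
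\end{claim}
\begin{proof}[Proof of Claim~\ref{rows}]
We have
\[
\int(1-k)s'\,dq=m-\kappa+\sum_t\int k\,s'_{t-1}h'_t\,dq
\]
and, by~\eqref{overlap},
\[
\int(1-k)a_ts'\,dq=\eta^2m_{t-1}-\int k\,a_ts'_{t-1}\,dq-\int(1-k)a_t(s'_{t-1}-s')\,dq.
\]
Combining these with~\eqref{phi}, the row integral of $\zeta$ at $y$ is
\[
m-\kappa-\Delta+g(y)+e_0(y)+o(\Delta),\quad\text{where}\quad e_0=\sum_t\int(1-k)a_t(s'_{t-1}-s')\,dq\geq0.
\]
Now $\E_t[s'_{t-1}-s']\leq b\eta s'_{t-1}$, so~\eqref{overlap} gives $\E e_0(y)\leq b^2\eta^3=o(\Delta)$. Integrating over $y$ first, and using $s\leq s_{t-1}$ and~\eqref{overlap}, we also get
\[
\int e_0\,d\sigma\leq\sum_t\eta^2(m_{t-1}-m)\leq b^2\eta^3=o(\Delta).
\]
The columns are symmetric. The error term $o(\Delta)$ in the row and column integrals is uniform, so we can choose $I=m-\kappa-\Delta+o(\Delta)$ small enough that $e,e'\geq0$.
\end{proof}

We record that
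\begin{equation}\label{estimates}
\begin{aligned}
(1-2\eta)^b&=m^2-\Delta+o(\Delta),\\
mI&=m^2(1-\kappa)-2\Delta+o(\Delta).
\end{aligned}
\end{equation}
The first follows from $1-2\eta=(1-\eta)^2-\eta^2$, and the second from $\kappa m(1-m)=(1+o(1))\Delta$. The total error to be removed is
\[
D=\iint\zeta\,d\sigma\,d\tau-mI=\int(g+e)\,d\sigma=\int(g'+e')\,d\tau\geq0.
\]

\begin{claim}\label{concentrate}
$\Prob(D<(1-\gamma)\Delta)=o(\Delta)$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{concentrate}]
Let $T_t=\iint\zeta_ts_ts'_t\,dp\,dq$, so that $D=T_b-mI$. By~\eqref{martingale}, $T_t/(1-2\eta)^t$ is a martingale starting at $1-\kappa$. Hence $\E D=(1+o(1))\Delta$, by~\eqref{estimates}.

To bound its increments, write $T_t=m_t^2-B_t$, where $B_t=\iint(1-\zeta_t)s_ts'_t\,dp\,dq\leq2\delta$. Then
\[
B_t-B_{t-1}=\iint(\zeta_{t-1}-\zeta_t)s_ts'_t\,dp\,dq-\iint(1-\zeta_{t-1})(s_{t-1}s'_{t-1}-s_ts'_t)\,dp\,dq.
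\]
As $0\le\zeta_{t-1}-\zeta_t\leq2a_t$, the first integral lies in $[0,2\eta^2]$ by~\eqref{overlap}. As
\[
0\le s_{t-1}s'_{t-1}-s_ts'_t\leq s_{t-1}s'_{t-1}(h_t+h'_t),
\]
the second lies in $[0,4\delta\eta]$ by~\eqref{steps}. Also $m_t^2-(1-2\eta)m_{t-1}^2=\eta^2m_{t-1}^2$. Thus $T_t-(1-2\eta)T_{t-1}=O(\delta^2)$, and the martingale has increments $O(\delta^2)$. By Azuma's inequality, the probability in question is at most
\[
\exp\big(-\Omega(\Delta^2/(b\delta^4))\big)=\exp(-\Omega(b))=o(\Delta).\qedhere
\]
\end{proof}

We now cancel most of the errors against each other. Let $\Lambda=D+\gamma\Delta$, and
\[
\pi_0(y,z)=\frac{\zeta(y,z)}{\Lambda}\sum_{t\neq l}g_t(y)g'_l(z).
\]
By~\eqref{gbounds}, $0\leq\pi_0\leq4\delta^2\zeta/(\gamma\Delta)=o(1)\zeta$. By Claim~\ref{concentrate}, $\Lambda\geq\Delta$ except with probability $o(\Delta)$. Therefore~\eqref{cross} gives
\begin{equation}\label{pizero}
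\E[ss'\pi_0]\leq b^2(\kappa\eta)^2/\Delta+o(\Delta)=(1+o(1))\Delta.
\end{equation}

Let $x(y)$ and $x'(z)$ be the amounts by which the row and column integrals of $\zeta-\pi_0$ exceed $I$. For all $y$ and $t$, we have
\[
D\;\geq\;\sum_{l\neq t}\int\zeta(y,z)g'_l(z)\,d\tau(z)\;\geq\;\int g'\,d\tau-3\delta^2-4\delta^2\;=\;D-o(\Delta),
\]
using~\eqref{gbounds}, $\int(1-\zeta)\,d\tau\leq2\delta$ and Claim~\ref{rows}. Consequently
\[
0\leq x(y)\leq e(y)+\frac{(\gamma+o(1))\Delta}{\Lambda}\,g(y).
\]
Also $x(y)\leq m-I=O(\delta)$. As $\int g\,d\sigma\leq\Lambda$, Claims~\ref{rows} and~\ref{concentrate} and~\eqref{cross} give
\begin{equation}\label{leftover}
\int x\,d\sigma\leq(\gamma+o(1))\Delta\qquad\text{and}\qquad\E[s(y)x(y)]\leq(\gamma+o(1))\Delta.
\end{equation}
The same bounds hold for $x'$, and $\int x\,d\sigma=\int x'\,d\tau$.

Apply Lemma~\ref{gadget} to $x$ and $x'$, with $2\delta$ in place of $\kappa$. We get a function $\pi_1$ with row integrals $x$ and column integrals $x'$ such that
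\[
-(\gamma+o(1))\Delta\zeta\leq\pi_1\leq(1+o(1))(x+x')\zeta.
\]
Let $\theta=(\zeta-\pi_0-\pi_1)/I$. Then $\theta$ is $1$-regular and vanishes where $k=1$, and
\[
0\leq\theta\leq M:=\big(1+(\gamma+o(1))\Delta\big)/I.
\]
Where $k=0$, \eqref{martingale} gives $\E[ss'\zeta]=(1-2\eta)^b$. Hence, by~\eqref{estimates}, \eqref{pizero} and~\eqref{leftover},
\[
(1-\delta)I\,\E[ss'\theta]\geq m^2(1-\delta)-(2+2\gamma+o(1))\Delta\geq mI,
\]
where the last step uses $\kappa=\delta+3\gamma\Delta$. So (i)--(iii) in Lemma~\ref{criterion} hold. Finally, by~\eqref{estimates},
\[
\frac1{mM}=1-\kappa-(2+\gamma+o(1))\Delta\geq1-\delta-(2+5\gamma)\Delta.
\]
Lemma~\ref{criterion} therefore gives the required couplings.
\end{proof}

Iterating this lemma improves Theorem~\ref{flat} for large $r$.

\begin{theorem}\label{flatlarge}
For each $\gamma\in(0,1)$ there is some $C$ such that, for all $r\geq2$, every $1/((2+5\gamma)r+C)$-flat $r$-system is realisable.
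\end{theorem}
\begin{proof}
Choose $C$ so that every $\delta\in(0,1/C]$ is small enough for Lemma~\ref{manysteps} and satisfies $5(b+2)\leq1/\delta$, where $b=\lceil\delta^{-1/4}\rceil$. We use induction on $r$. Let $\delta=1/((2+5\gamma)r+C)$. If $r<b+2$, then $\delta\leq1/(5r)$ and Theorem~\ref{flat} applies. Otherwise, Lemma~\ref{manysteps} writes the system as an average of $\delta'$-flat systems with $b$ fixed coordinates, where
\[
\frac1{\delta'}=\frac{1}{\delta(1+(2+5\gamma)b\delta)}\geq\frac1\delta-(2+5\gamma)b=(2+5\gamma)(r-b)+C.
\]
Deleting the fixed coordinates and using induction, we see that each of these is realisable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
Choose $\gamma\in(0,1)$ with $(1+2\gamma)(2+5\gamma)<2+\e$, take $C$ from Theorem~\ref{flatlarge}, and let $\delta=1/((2+\e)r)$. For large $r$, Lemma~\ref{balance} applies and $(1+2\gamma)\delta\leq1/((2+5\gamma)r+C)$. Thus $\PP(G)$ is the average of two realisable systems, and Proposition~\ref{realise} completes the proof.
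\end{proof}

\section{Limitations of our method and possible improvements}\label{sec:limits}

The constant $2$ in Theorem~\ref{large} comes from the first two contributions described in Section~\ref{sec:sketch}. These are the shrinking of the classes and the correlation between vertices with common non-neighbours. Since flatness is a pointwise condition, we pay for both in full at every step and for every outcome of the earlier choices. An induction hypothesis which allows rare exceptions might do better. We do not know whether $r(1-\hd^*_r)$ converges, nor whether the constant $2\sqrt2-2$ in~\eqref{gap} is the true one.

For small $r$, the constant in Theorem~\ref{main} has not been optimised. As $N$ grows, the proof of Lemma~\ref{onestep} only needs $N$ to fall by $4+o(1)$, and Lemma~\ref{remove} causes a further loss. Adjustments of this kind will not give sharp results. In particular, our argument does not settle the one remaining case of the conjecture in~\cite{M17}, that partite minimum degree $3n/4$ is enough when $r=3$. The best bound we know of there remains that of~\cite{ABLP}.

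\end{document}
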